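\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bSC}{\mathbf{SC}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\wh}{\widehat}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Higher copairings and localization]{Higher copairings and localization in symplectic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

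\begin{abstract}
The copairing on the Floer complex of a Liouville domain is nilpotent. We show that, together with the homotopies that express its cyclic symmetry, it defines an invertible element in Tate cohomology. We use this to compute the $\Z/p$-Tate cohomology of the symplectic cochain complex of every Liouville domain. It follows that symplectic cohomology in characteristic $p$ is infinite dimensional as soon as its circle action is nontrivial or, in the graded case, as soon as it has a class outside the range of degrees of ordinary cohomology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Cieliebak and Oancea~\cite{CO} describe the Rabinowitz Floer homology ring as the homology of a cone. The map whose cone is taken comes from a copairing $c_0$ on Floer chains. This copairing is symmetric only up to a homotopy $Q_0$, which distinguishes their $A_2^+$-algebras from pre-Calabi--Yau algebras. As a homology class $c_0$ carries little information: it comes from the intersection form of the filling, and it is often zero.

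A basic question about these groups is whether symplectic cohomology, and with it Rabinowitz Floer homology, is always either zero or infinite dimensional. As Shende points out~\cite{Shende}, a positive answer would imply Viterbo's algebraic Weinstein conjecture~\cite{Viterbo}, and so the Weinstein conjecture for Liouville boundaries. The natural way to produce infinitely many classes from one is to iterate orbits. In characteristic $p$ this is done by the equivariant pair-of-pants product of Seidel~\cite{Seidel15} and Shelukhin--Zhao~\cite{SZ}, which for each Hamiltonian becomes an isomorphism once the equivariant parameter $u$ is inverted. By itself this does not bound the size of symplectic cohomology from below, because a class may become more and more divisible by $u$ as the slope grows.

In this paper we show that the homotopies which continue $Q_0$ control this divisibility, uniformly in the Hamiltonian. The argument uses closed strings only. It needs no Weinstein structure, polarization or grading.

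{\bf Results of the paper.}
Let $W$ be a connected Liouville domain of dimension $2n>0$, let $p$ be a prime and put $G=\Z/p$. Coefficients are in $k=\F_p$ unless stated otherwise. We write $SH^*(W)$ for the unital theory, which is $S\mathbb{H}_{-*}(W)$ in~\cite{CO}. It is graded by $\Z/2$, and by $\Z$ if a trivialization of the canonical bundle is given. We call the latter \emph{the graded case}. The group $H^*(G;k)$ is free over $k[u]$ on $1$ and $\theta$, with $|u|=2$ and $|\theta|=1$.

The sphere with $p$ outputs, which $G$ permutes by rotation, defines an equivariant class $Q$ in the $p$-th tensor power of the Floer complex. For $p=2$ it is represented by a sequence $q_0,q_1,q_2,\dots$ with $dq_0=0$ and $dq_{i+1}=q_i+\tau q_i$, where $\tau$ exchanges the factors. The first two terms are the copairing and the secondary copairing. We call the others \emph{higher copairings}.

{\bf Theorem A }(= Proposition~\ref{prop:Q}, Corollaries~\ref{cor:R} and~\ref{cor:strict}).
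{\em The class $Q$ is, up to sign, the image of the equivariant class of the diagonal in $W^p$. It divides $u^K$ for $K=2n^2p(p-1)$. If $p=2$ and $SH^*(W)\neq0$, then $q_{2n}\ne0$ in every chain model.}

Thus in characteristic $2$ the copairing can never be made strictly symmetric, unless the whole theory vanishes.

Rotation of loops makes the symplectic cochain complex into a complex $\bSC$ of $G$-modules. We form its Tate cohomology $\wh H_G(\bSC)$ \emph{after} the limit over slopes has been taken. Our main result computes it.

{\bf Theorem B (Localization) }(= Theorem~\ref{thm:loc}).
{\em For every Liouville domain and every prime, the equivariant product induces an isomorphism
$$
SH^*(W)((u))\langle\theta\rangle\;\cong\;\wh H_G\bigl(SH^*(W)^{\otimes p}\bigr)\;\xrightarrow{\ \cong\ }\;\wh H_G(\bSC).
$$}

Here $V\langle\theta\rangle$ stands for $V\oplus\theta V$, and the first isomorphism multiplies the degrees in $SH^*(W)$ by $p$.

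By the \emph{circle spectral sequence} we mean the spectral sequence of $S^1$-equivariant symplectic cohomology. It starts with $SH^*(W)[[u]]$, and its first differential is $u$ times the BV operator $\Delta$.

{\bf Theorem C }(= Theorem~\ref{thm:deg} and Corollary~\ref{cor:dil}).
{\em If $SH^*(W;\F_p)$ is finite dimensional, then its circle spectral sequence degenerates. In particular, for every Liouville subdomain of a domain with a dilation over $\F_p$, symplectic cohomology and Rabinowitz Floer homology over $\F_p$ are either zero or infinite dimensional. If $SH^*(W;\Z)$ is finitely generated, then the rational circle spectral sequence degenerates.}

The Conley--Zehnder index of an orbit satisfies $|\mu(x^p)-p\mu(x)|\le n(p-1)$. The last result says that homology classes can be iterated subject to the same inequality.

{\bf Theorem D }(= Theorem~\ref{thm:it} and Corollary~\ref{cor:range}).
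{\em In the graded case we have, for every $j\in\Z$,
$$
\dim SH^j(W)\;\le\;\sum_{i=0}^{2n(p-1)}\dim SH^{pj-i}(W).
$$
If $SH^*(W)$ is finite dimensional, then it is concentrated in degrees $0,\dots,2n$ and the ring $SH^0(W)$ is a product of fields.}

{\bf What is not proved.}
These results fall short of the zero-or-infinite dichotomy, and they do not prove the Weinstein conjecture. They reduce the dichotomy in characteristic $p$ to domains whose symplectic cohomology resembles the cohomology of a space with trivial circle action. A boundary without closed Reeb orbits would give exactly such a domain, and our method cannot exclude it.

{\bf Relation to other work and future directions.}
The equivariant product is due to Seidel~\cite{Seidel15} for $p=2$ and to Shelukhin and Zhao~\cite{SZ} for all $p$. The idea of inverting it by an equivariant coproduct is also due to Shelukhin and Zhao, who compute the composition in local Floer cohomology. We compute both compositions globally in terms of the single class $Q$. This gives a bound which is independent of the Hamiltonian and therefore survives the direct limit. Without symmetry, the surface operations and their topological nature were established by Seidel and Ritter~\cite{Seidel08,Ritter}.

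Theorem B is a symplectic analogue of the Segal conjecture for $\Z/p$, and of Kaledin's noncommutative Cartier isomorphism~\cite{Kaledin}. Rezchikov~\cite{Rezchikov} has constructed cyclotomic structures on symplectic cohomology under framing assumptions, and it would be interesting to lift Theorem B to that setting. In characteristic zero the situation is different. There the periodic theories of~\cite{ACF,Zhao} forget most of symplectic cohomology, as they do for loop spaces~\cite{Goodwillie}. Moreover, algebras of differential operators are then Calabi--Yau with finite dimensional Hochschild homology, which obstructs a purely algebraic approach to the dichotomy; see~\cite{HSW}.

\section{Equivariant Floer operations}\label{sec:operations}

We work in the derived category $\cD$ of complexes of $kG$-modules. The notation $E$, $H_G$, $\wh H_G$, $H_{(m)}$ and the facts that we need about $\cD$ are collected in Appendix~\ref{sec:appendix}. For odd $p$ we use the usual orientations~\cite{Ritter,SZ}. An overall sign in any of the relations below would not affect the arguments.

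\subsection{Floer complexes}
Let $\wh W$ be the completion of $W$, with radial coordinate $r$. Call $a>0$ \emph{admissible} if $pa$ is not the period of a closed Reeb orbit. Then $a$ is not a period either. Choose a $1$-periodic Hamiltonian $H_a$ which equals $ar$ at infinity and whose orbits of periods $1$ and $p$ are nondegenerate. Write $C_a=CF^*(H_a)$, so that $SH^*(W)=\varinjlim_a H(C_a)$.

The Hamiltonian $H_a^{(p)}(t)=pH_a(pt)$ is invariant under $t\mapsto t+1/p$. We recall from~\cite{Seidel15,SZ} how this symmetry is realized on chains. Fix an invariant Morse--Smale gradient flow on $E=S^\infty$ which preserves the spheres $S^{2N+1}$ and has $p$ critical points in each index. Choose generic almost complex structures $J_{t,w}$, for $t\in S^1$ and $w\in E$, which are invariant under the simultaneous action of $G$ on $t$ and $w$. Set
$$
\bC_a=\prod_{v\in \mathrm{Crit}(E)} v\otimes CF^*(H_a^{(p)}).
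$$
The differential counts, up to translation, pairs consisting of a gradient line $w:\R\to E$ and a Floer cylinder for $H_a^{(p)}$ and $J_{t,w(s)}$. This is a complex of $G$-modules, and $\bC_a^G$ is the equivariant Floer complex of~\cite{Seidel15,SZ}.

The filtration by the index of $v$ is complete, and its second page is $H^*(E;HF^*(H_a^{(p)}))$. Since $E$ is contractible, $H(\bC_a)=HF^*(H_a^{(p)})$. Continuation maps are defined in the same way and commute with $G$. We choose admissible slopes $a_i\nearrow\infty$ and let $\bSC$ be the telescope of the complexes $\bC_{a_i}$. Its cohomology is $SH^*(W)$.

\subsection{Surfaces with symmetry}

\begin{definition}
A \emph{$G$-surface} is a punctured Riemann surface $S$ with a holomorphic action of $G$ and an invariant collection of input and output cylindrical ends. Each orbit of ends is labelled by an admissible slope $a$ and is of one of two kinds:
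\begin{itemize}
\item a \emph{free orbit}, which consists of $p$ ends indexed by $G$, each of weight $a$;
\item a \emph{fixed end} of weight $pa$, on which the generator of $G$ acts by $t\mapsto t+1/p$.
\end{itemize}
We allow at most one fixed input and at most one fixed output. Every component must have an output, and its total output weight must be at least its total input weight.
\end{definition}

To a free orbit we assign $C_a^{\otimes p}$ and to a fixed end we assign $\bC_a$. Let $X_{\rm in}$ and $X_{\rm out}$ be the tensor products of these complexes over the inputs and over the outputs.

\begin{proposition}\label{prop:TQFT}
A $G$-surface defines an even morphism $\Phi(S):X_{\rm in}\to X_{\rm out}$ in $\cD$ with the following properties.
\begin{enumerate}
\item[(a)] It is unchanged under deformation through $G$-surfaces.
\item[(b)] Gluing the outputs of $S_1$ to the inputs of $S_2$ gives $\Phi(S_2)\Phi(S_1)$.
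\item[(c)] If $S_1$ has no fixed end, then $\Phi(S_1\sqcup S_2)=\Phi(S_1)\otimes\Phi(S_2)$.
\item[(d)] If $S=G\times S_0$, then $\Phi(S)$ is the $p$-th tensor power of the ordinary operation of $S_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We carry out the construction of~\cite{Ritter} with parameters, as in~\cite{Seidel15,SZ}.

\emph{Step 1. Definition.}
By the condition on weights there is an invariant $1$-form $\beta$ on $S$ with $d\beta\le0$ which equals the weight times $dt$ far out on each end. A Floer datum is a pair $(\mathcal K,J)$. Here $\mathcal K$ is a $1$-form on $S$ with values in Hamiltonians, equal to $r\beta$ outside a compact subset of $\wh W$, and $J$ is a family of compatible almost complex structures of contact type at infinity.

Choose an equivariant family of Floer data parametrized by $(w,w')\in E\times E$. Far out on a free end we require the datum which defines $C_a$. Far out on a fixed end we require $(H_a^{(p)}dt,J_{t,w})$. Choose also an invariant function $\sigma:S\to\R$ which is constant on the free ends and equals the coordinate $s$ plus a constant on the fixed ends.

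For a cell $\kappa$ of $E$ consider triples $(w',w,y)$. Here $w'\in\kappa$, the map $w:\R\to E$ is a parametrized gradient line, and $y:S\to\wh W$ solves
$$
(dy-X_{\mathcal K})^{0,1}=0,
$$
with the datum at $z\in S$ taken at the parameter $(w(\sigma(z)),w')$.

The group $G$ acts freely on each factor $E$. So equivariance does not restrict the perturbations near any given point, and the moduli spaces are regular for generic data. This remains true for data which depend on only one of $w$ and $w'$. Once the limits of $w$ are fixed, the parameters range over a compact set. The form $\beta$ does not depend on them, so the maximum principle and the energy bound hold uniformly. By exactness there is no bubbling.

Hence the ends of the one-dimensional spaces are of three kinds. The point $w'$ reaches $\partial\kappa$; or a cylinder breaks off at a free end; or $w$ breaks, together with $y$ at the fixed end on that side if there is one. The count of rigid triples is therefore a $G$-chain map
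$$
C_*(E)\otimes\widetilde X_{\rm in}\longrightarrow\widetilde X_{\rm out}.
$$
Here $\widetilde X=X$ if that side has a fixed end. Otherwise $\widetilde X$ is the tensor product of $X$ with the Morse cochain complex of $E$, and the natural map $X\to\widetilde X$ is an isomorphism in $\cD$. This defines $\Phi(S)$.

\emph{Step 2. Properties.}
The choices of $\beta$, $\sigma$ and Floer data form a contractible space. A path of choices over a path of $G$-surfaces gives an equivariant chain homotopy. This proves (a), and shows that $\Phi(S)$ does not depend on the choices.

For (b) use data independent of $w'$. Glue with necks of length $\ell$, and translate the two functions $\sigma$ by $\ell$ relative to each other. They then match on a fixed neck. On the free necks the data do not depend on $w$, so we may interpolate $\sigma$ arbitrarily. As $\ell\to\infty$ the gradient line and the map break simultaneously. By the gluing theorem the resulting boundary points are the pairs counted by $\Phi(S_2)\Phi(S_1)$.

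For (c) let the data on $S_1$ depend on $w'$ only and those on $S_2$ on $w$ only. The moduli spaces are then products. For (d) use one regular datum, independent of both parameters, on all $p$ copies of $S_0$.
\end{proof}

We write $m$ for the pair-of-pants product and $e$ for the unit. For small $\epsilon>0$ the PSS map~\cite{PSS,Ritter} identifies $H(C_\epsilon)$ with the ring
$$
B=H^*(W).
$$
If no period lies in $[a,a+\epsilon]$, then continuation identifies $H(C_a)$ with $H(C_{a+\epsilon})$, and $m$ makes $H(C_a)$ a unital $B$-module. By Lemma~\ref{lem:steenrod}, the morphism $m^{\otimes p}$ makes $C_a^{\otimes p}$ a module over $B^{\otimes p}$ in $\cD$. So every $b\in H_G(B^{\otimes p})$ defines an endomorphism
$$
b\,\cdot\;=\;m^{\otimes p}(b\otimes 1):C_a^{\otimes p}\to C_a^{\otimes p}.
$$
This is a $u$-linear, associative and unital action of the ring $H_G(B^{\otimes p})$.

\section{Higher copairings}\label{sec:copairings}

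Let $G$ act on $\C P^1$ by multiplication by $\zeta=e^{2\pi i/p}$, and let $\mu_p$ be the set of $p$-th roots of unity. Let $S_Q=\C P^1\setminus\mu_p$, with one free orbit of outputs of small slope $\epsilon$. We define
$$
Q=\Phi(S_Q)\in H_G(C_\epsilon^{\otimes p})=H_G(B^{\otimes p}).
$$
By Lemma~\ref{lem:steenrod} the right-hand side is the Borel cohomology $H^*_G(W^p)$, completed with respect to degree in the ungraded case. The diagonal in $W^p$ is an invariant cooriented submanifold of codimension $2d$, where
$$
d=n(p-1).
$$
Let $\delta\in H_G^{2d}(W^p)$ be its class.

\begin{proposition}\label{prop:Q}
We have $Q=\pm\delta$. The component of $Q$ in $H^{2d}(G;B^{\otimes p})$ is $c\,u^d\cdot1^{\otimes p}$ with $c\in k^\times$, and the other components have coefficients of positive degree in $B^{\otimes p}$.
\end{proposition}

\begin{proof}
The PSS map $\iota$ counts solutions on a plane with one output whose value at a marked point lies on a given chain. The Hamiltonian term vanishes near the marked point. All solutions considered here lie in the interior of a fixed enlargement $W'$ of $W$, so we may use the simplicial chains of $(W',\partial W')$ as a model for $H^*(W)$.

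Subdivide the product cell structure of $(W')^p$ invariantly so that the diagonal is a subcomplex. Take $p$ planes, permuted by $G$, with generic data depending equivariantly on $w'\in E$. Count solutions whose $p$ marked values lie on a given cell. This defines a morphism
$$
\iota_p:C_*\bigl((W')^p,\partial (W')^p\bigr)\to C_\epsilon^{\otimes p}
$$
in $\cD$. The product chains form a quasi-isomorphic subcomplex. On it we can deform the data to one regular datum which is the same on all planes and independent of $w'$. So $\iota_p$ restricts to $\iota^{\otimes p}$ there. Consequently $\iota_p$ sends the fundamental cycle of the diagonal to $\delta$.

On $S_Q$ use data which depend on $w'$ only, with Hamiltonian term supported in $p$ disjoint discs around the punctures. Stretch the necks along the boundaries of these discs, all by the same length. In the limit $S_Q$ becomes a closed sphere with $p$ planes attached at their marked points. On the sphere there is no Hamiltonian term, so the map is constant by exactness. Constant spheres are regular, and the evaluation map of the planes is transverse to the diagonal. By Gromov compactness and gluing at the nodes, as in~\cite{PSS}, the limit configurations are exactly those counted by $\iota_p$ on the diagonal. The neck length thus provides an equivariant homotopy, and $Q=\pm\delta$.

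The class $\delta$ has total degree $2d$. So its component in $H^i(G;B^{\otimes p})$ has coefficients of degree $2d-i$. The component with $i=2d$ is the restriction of $\delta$ to a point of the diagonal. This is the Euler class of the normal representation $(\C^p/\C)^{\oplus n}$, which contains each nontrivial character of $G$ exactly $n$ times. It equals $\bigl((p-1)!\,u^{p-1}\bigr)^n=(-1)^nu^d$.
\end{proof}

\begin{corollary}\label{cor:R}
There is $R\in H_G(B^{\otimes p})$ with $RQ=u^K$, where $K=2n^2p(p-1)$.
\end{corollary}

\begin{proof}
Write $Q=c(u^d-\nu)$. The coefficients of $\nu$ have positive degree, and $B^{\otimes p}$ vanishes in degrees $\ge N:=2np$. So $\nu^N=0$. Put
$$
R=c^{-1}\sum_{i=0}^{N-1}u^{d(N-1-i)}\nu^i .
$$
Since $u$ is central, $RQ=u^{dN}-\nu^N=u^K$.
\end{proof}

\begin{corollary}\label{cor:strict}
Let $p=2$ and $SH^*(W)\ne0$. Let $X$ be any complex with cohomology identified with $SH^*(W)$, and let $(q_i)_{i\ge0}$, $q_i\in X\otimes X$, represent the image of $Q$ in $H_G(X\otimes X)$. Then $q_{2n}\neq0$.
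\end{corollary}

\begin{proof}
Choose a chain map $\pi:X\to SH^*(W)$ which induces the identification. By Proposition~\ref{prop:Q}, the element $(\pi\otimes\pi)q_{2n}$ equals $1\otimes1$ modulo the image of $1+\tau$. The unit is nonzero, so $1\otimes1$ is not in that image by Lemma~\ref{lem:power}.
\end{proof}

\section{Localization}\label{sec:localization}

\subsection{Product and coproduct}
We use three more $G$-surfaces, again with $G$ acting by rotation:
\begin{itemize}
\item $S_\sP=\C P^1\setminus(\mu_p\cup\{0\})$, with inputs $\mu_p$ and fixed output $0$;
\item $S_\sD=\C P^1\setminus(\mu_p\cup\{\infty\})$, with fixed input $\infty$ and outputs $\mu_p$;
\item $S_\sA=\C P^1\setminus(\mu_p\cup\{0,\infty\})$, with inputs $\mu_p$, fixed input $\infty$ and fixed output $0$.
\end{itemize}
Fix an admissible slope $a$. Choose $\epsilon>0$ so small that no period lies in $(0,2p\epsilon]$ or in $[pa,p(a+2\epsilon)]$. Continuation maps between the slopes $a$, $a+\epsilon$, $a+2\epsilon$, and between $\epsilon$ and $2\epsilon$, are then quasi-isomorphisms. They are isomorphisms in $\cD$, and we omit them from the notation. The three surfaces define
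$$
\sP_a:C_a^{\otimes p}\to\bC_a,\qquad
\sD_a:\bC_a\to C_a^{\otimes p},\qquad
\sA_a:C_\epsilon^{\otimes p}\otimes\bC_a\to\bC_a .
$$

\begin{lemma}\label{lem:deform}
Consider connected $G$-surfaces with nontrivial action whose quotient has genus zero. Two of them are deformation equivalent if they have the same labelled ends and the same rotation angles at their interior fixed points.
\end{lemma}

\begin{proof}
After filling in the punctures, such a surface is a cyclic cover of the sphere. It is branched at the images of the fixed points and fixed ends, and there is at least one branch point. The cover is determined by the branch points and their local monodromies, and these monodromies are given by the rotation angles. The space of configurations of distinct points on the sphere, with cylindrical coordinates at some of them, is connected.

So we may assume that the two surfaces differ only in how the cylindrical coordinates are lifted to the cover. At a fixed end, two lifts differ by a rotation of the coordinate $t$, which is a deformation. At a free orbit, two lifts differ by a deck transformation. This is realized by carrying the puncture in the quotient around a branch point a suitable number of times.
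\end{proof}

\begin{proposition}\label{prop:relations}
The following relations hold in $\cD$:
\begin{align}
\sD_a\,\sP_a&=m^{\otimes p}(Q\otimes1),\label{eq:DP}\\
\sP_a\,m^{\otimes p}(1\otimes\sD_a)&=\sA_a\bigl(m^{\otimes p}(1\otimes Q)\otimes1\bigr),\label{eq:PD}\\
\sA_a(e^{\otimes p}\otimes1)&=1.\label{eq:unit}
\end{align}
Moreover, the morphisms $\sP_a$ commute with continuation maps.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:TQFT}(b)--(d), each side of each relation is the operation of a connected $G$-surface. Its quotient is glued from genus zero pieces along a tree, so it has genus zero. In each relation the two sides have the same ends.

The surface $S_\sP$ has one interior fixed point, with rotation $\zeta^{-1}$. The surface $S_\sD$ has one, with rotation $\zeta$. The surface $S_Q$ has one of each kind, and the other pieces have none. So in~\eqref{eq:DP} and~\eqref{eq:PD} both sides have two fixed points with rotations $\zeta^{\pm1}$, and in~\eqref{eq:unit} neither side has any. The relations follow from Lemma~\ref{lem:deform} and Proposition~\ref{prop:TQFT}(a). The last assertion follows in the same way, by gluing cylinders to the inputs or to the output of $S_\sP$.
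\end{proof}

\begin{proposition}\label{prop:uniform}
For every admissible $a$ there is a morphism $\Psi_a:\bC_a\to C_a^{\otimes p}$ in $\cD$ with
$$
\Psi_a\sP_a=u^K,\qquad \sP_a\Psi_a=u^K .
$$
\end{proposition}

\begin{proof}
Put $\Psi_a=m^{\otimes p}(R\otimes\sD_a)$, with $R$ as in Corollary~\ref{cor:R}. By~\eqref{eq:DP}, the composition $\Psi_a\sP_a$ is the action of $RQ=u^K$. Now insert $R$ in the first input of~\eqref{eq:PD}. Using~\eqref{eq:unit} we get
$$
\sP_a\Psi_a=\sA_a(RQ\otimes1)=u^K\sA_a(e^{\otimes p}\otimes1)=u^K. \qedhere
$$
\end{proof}

\subsection{Passage to the limit}
The exponent $K$ depends only on $n$ and $p$. This is what allows us to take the limit over slopes before inverting $u$.

\begin{theorem}[Localization]\label{thm:loc}
There is a morphism $\sP:SH^*(W)^{\otimes p}\to\bSC$ in $\cD$, compatible with the morphisms $\sP_{a_i}$, which induces an isomorphism on $\wh H_G$. Hence
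$$
\wh H_G(\bSC)\cong SH^*(W)((u))\langle\theta\rangle .
$$
\end{theorem}

\begin{proof}
Put $X=\bigoplus_iH(C_{a_i})^{\otimes p}$ and $Y=\bigoplus_i\bC_{a_i}$. Let $\chi$ denote the sum of the continuation maps on either object. Tensor powers commute with direct limits, so we have exact triangles
$$
X\xrightarrow{1-\chi}X\longrightarrow SH^*(W)^{\otimes p},\qquad
Y\xrightarrow{1-\chi}Y\longrightarrow\bSC .
$$
By Lemma~\ref{lem:steenrod} and Proposition~\ref{prop:relations}, the morphism $\bigoplus\sP_{a_i}:X\to Y$ commutes with $\chi$. Complete it to a morphism of triangles and call the third component $\sP$.

By Proposition~\ref{prop:uniform}, both compositions of $\bigoplus\sP_{a_i}$ with $\bigoplus\Psi_{a_i}$ equal $u^K$. So $\bigoplus\sP_{a_i}$ induces an isomorphism on $\wh H_G$. By the five lemma so does $\sP$. The last formula is Lemma~\ref{lem:power}.
\end{proof}

\section{Finite dimensional symplectic cohomology}\label{sec:finite}

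\subsection{The circle action}
Recall that $S^1$-equivariant Floer cohomology is defined like $\bC_a^G$, with $E/S^1=\C P^\infty$ in place of $E/G$ and with Hamiltonians that depend on the parameter~\cite{Seidel08,BO,Zhao}. The filtration by Morse index gives, in the limit over slopes, the circle spectral sequence. We compare it with the \emph{$G$-spectral sequence}, which comes from the filtration of $\Hom_G(C_*(E),\bSC)$ by cell dimension.

\begin{lemma}\label{lem:compare}
If the $G$-spectral sequence degenerates, then so does the circle spectral sequence.
\end{lemma}

\begin{proof}
Fix a slope and let $T=\Hom_G(C_*(E),\bC_a)$. Give $T$ the total filtration, by cell dimension plus Morse index. It receives a filtered map from $T$ with the filtration by cell dimension, namely the identity. It also receives one from $\bC_a^G$ with the filtration by Morse index. On second pages these maps are the pullbacks along the two projections $(E\times E)/G\to E/G$, with coefficients in Floer cohomology. They are isomorphisms. So from the second page on, the $G$-spectral sequence agrees with that of $\bC_a^G$.

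The spectral sequence of a family is natural under pullback~\cite{Hutchings}. For $E/G\to E/S^1$, the filtered chain map counts continuation cylinders coupled to two half gradient lines, one in each base, whose endpoints lie over the same point of $E/S^1$. On second pages it is the identity of Floer cohomology tensored with $H^*(BS^1;k)\to H^*(BG;k)$, which is injective.

All these maps commute with continuation from the second page on, and pages commute with direct limits. So the circle spectral sequence maps to the $G$-spectral sequence, injectively on the second page. If the differentials of the target vanish, then those of the source vanish by induction on the page.
\end{proof}

\begin{theorem}\label{thm:deg}
If $SH^*(W;\F_p)$ is finite dimensional, then its circle spectral sequence degenerates. In particular $\Delta=0$.
\end{theorem}

\begin{proof}
Let $b=\dim SH^*(W)$. Choose a deformation retraction of the complex of vector spaces $\bSC$ onto its cohomology. By the perturbation lemma, $\Hom_G(C_*(E),\bSC)$ is filtered homotopy equivalent to $SH^*(W)[[u]]\langle\theta\rangle$ with some differential $d'$. The equivalence and $d'$ are linear over $k[[u]]$. Hence
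$$
\dim_{k((u))}\wh H_G(\bSC)=2b-2\operatorname{rank}d' .
$$
By Theorem~\ref{thm:loc} the left-hand side equals $2b$. So $d'=0$, and Lemma~\ref{lem:compare} applies.
\end{proof}

A \emph{dilation} is a class $x$ with $\Delta x=1$, see~\cite{SS}. We say that $W$ has a \emph{higher dilation} if $u^j\cdot1$ is zero on some page of the circle spectral sequence, for some $j$.

\begin{corollary}\label{cor:dil}
(i) Suppose that $W$ has a higher dilation over $\F_p$, or is a Liouville subdomain of a domain with a dilation over $\F_p$. Then $SH^*(W;\F_p)$ and the Rabinowitz Floer homology of $\partial W$ over $\F_p$ are either both zero or both infinite dimensional.

(ii) If $SH^*(W;\Z)$ is finitely generated, then the circle spectral sequence over $\mathbb Q$ degenerates.
\end{corollary}

\begin{proof}
(i) Viterbo restriction preserves the unit and $\Delta$, so a dilation passes to subdomains~\cite{SS}. Thus $W$ has a higher dilation in both cases. If $SH^*(W)$ is finite dimensional, then the spectral sequence degenerates and so $1=0$.

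By the long exact sequence of~\cite{CFO}, Rabinowitz Floer homology is the cone of a map to $SH^*(W)$ from its dual, and this map factors through $H^*(W)$. So it vanishes if $SH^*(W)$ does, and it is infinite dimensional if $SH^*(W)$ is.

(ii) Choose $N$ such that $SH^*(W;\Z[1/N])$ is free. The symplectic cochain complex over $\Z[1/N]$ then retracts onto its cohomology. The perturbation lemma gives a differential $\sum_{i\ge1}u^i\delta_i$ on $SH^*(W;\Z[1/N])[[u]]$ which computes the circle spectral sequence over every field of characteristic prime to $N$. The first $\delta_i$ which is nonzero over such a field is a nonzero differential of that spectral sequence. By Theorem~\ref{thm:deg}, every $\delta_i$ therefore vanishes modulo all primes not dividing $N$. Hence $\delta_i=0$.
\end{proof}

\subsection{Iteration of cohomology classes}

\begin{theorem}\label{thm:it}
In the graded case we have, for every $j\in\Z$,
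$$
\dim SH^j(W)\le\sum_{i=0}^{2d}\dim SH^{pj-i}(W),\qquad d=n(p-1).
$$
\end{theorem}

\begin{proof}
Let $x_1,\dots,x_b\in SH^j(W)$ be linearly independent. Represent them in $H(C_a)$ for a large slope $a=a_i$. Each $x_l^{\otimes p}$ defines a class in $H_G(C_a^{\otimes p})$ by Lemma~\ref{lem:steenrod}. The surface $S_\sP$ has genus zero and one output, so $\sP_a$ has degree $0$. Let
$$
y_l\in H^{pj}_{(2d)}(\bSC)
$$
be the image of $\sP_a(x_l^{\otimes p})$. We claim that the $y_l$ are linearly independent.

Suppose that $\sum\lambda_ly_l=0$. The functor $H_{(2d)}$ commutes with telescopes, so after increasing $a$ the relation holds in $H_{(2d)}(\bC_a)$. Apply $\sD_a$. By~\eqref{eq:DP} we obtain
$$
\sum_l\lambda_l\;Q\cdot x_l^{\otimes p}=0\qquad\text{in }H_{(2d)}\bigl(H(C_a)^{\otimes p}\bigr).
$$
By Proposition~\ref{prop:Q}, the component of the left-hand side in cell dimension $2d$ is $c\sum\lambda_lx_l^{\otimes p}$. The $x_l$ are linearly independent in $H(C_a)$. So Lemma~\ref{lem:power} gives $\lambda_l=0$ for all $l$, which proves the claim.

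Finally, $H^{pj}_{(2d)}(\bSC)$ has a filtration by cell dimension whose $i$-th quotient is a subquotient of $SH^{pj-i}(W)$, for $0\le i\le 2d$.
\end{proof}

\begin{corollary}\label{cor:range}
In the graded case, if $SH^*(W)$ is nonzero in some degree $j<0$ (respectively $j>2n$), then it is nonzero in a sequence of degrees tending to $-\infty$ (respectively $+\infty$). If $SH^*(W)$ is finite dimensional, then it is concentrated in degrees $0,\dots,2n$ and $SH^0(W)$ is a product of fields.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:it} gives a nonzero class in a degree $j'$ with
$$
j'\le pj\qquad\text{and}\qquad j'-2n\ge p(j-2n).
$$
Iterating this proves the assertions on degrees.

Assume that $SH^*(W)$ is finite dimensional. It then vanishes in negative degrees, so restriction to the $0$-skeleton embeds $H^0_{(2d)}(\bSC)$ into $SH^0(W)$. For $0\ne x\in SH^0(W)$, the nonzero class constructed in the proof of Theorem~\ref{thm:it} restricts to $x^p$. Hence $SH^0(W)$ has no nonzero nilpotent elements. Being commutative and finite dimensional, it is a product of fields.
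\end{proof}

\appendix

\section{Equivariant complexes}\label{sec:appendix}

Complexes are graded by $\Z$ in the graded case and by $\Z/2$ otherwise. Give $E=S^\infty\subset\C^\infty$ its standard free $G$-cell structure, with one orbit of cells in each dimension. The differentials of $C_*(E)$ are alternately $g-1$ and the norm $1+g+\dots+g^{p-1}$, where $g$ generates $G$.

The derived category $\cD$ of complexes of $kG$-modules is triangulated and has direct sums and a tensor product over $k$. A morphism $X\to Y$ is a homotopy class of $G$-chain maps $C_*(E)\otimes X\to Y$. It is invertible if it induces an isomorphism on cohomology. Let $u\in H^2(G;k)$ be the Euler class of the standard character. It acts on all objects by tensor product and commutes with all morphisms. We set
$$
H_G(X)=H\bigl(\Hom_G(C_*(E),X)\bigr),\qquad \wh H_G(X)=H_G(X)[u^{-1}].
$$
The complex on the left is $X[[u]]\langle\theta\rangle$, with $u$ acting by the periodicity of $C_*(E)$. Replacing $E$ by its $m$-skeleton defines a functor $H_{(m)}$ on $\cD$. Unlike $H_G$, it commutes with direct sums, and hence with telescopes.

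The group $G$ acts on $X^{\otimes p}$ by cyclic permutation, with Koszul signs. The following lemma is due to Steenrod; see~\cite[Lemma~1.1]{May}.

\begin{lemma}\label{lem:steenrod}
Homotopic even chain maps $f,f':X\to Y$ satisfy $f^{\otimes p}=f'^{\otimes p}$ in $\cD$. Hence there is an isomorphism $X^{\otimes p}\cong H(X)^{\otimes p}$ in $\cD$ which is natural in $X$ and compatible with tensor products. In particular $H^*_G(W^p)\cong H^*(G;H^*(W)^{\otimes p})$, naturally in $W$. \qed
\end{lemma}

\begin{lemma}\label{lem:power}
Let $V$ be a graded vector space with a homogeneous basis $(v_i)$. Then $\wh H_G(V^{\otimes p})\cong V((u))\langle\theta\rangle$, where $v_i$ corresponds to $v_i^{\otimes p}$. For even $m>0$, the summand of $H_{(m)}(V^{\otimes p})$ in cell dimension $m$ is the cokernel of the norm, and the elements $v_i^{\otimes p}$ are linearly independent in it.
\end{lemma}

\begin{proof}
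The group $G$ fixes each $v_i^{\otimes p}$, because a $p$-cycle is even for odd $p$. Since $p$ is prime, the other basis tensors span a free $kG$-module. A free module has cohomology only in cell dimension $0$, so it contributes nothing to $\wh H_G$. On the span of the $v_i^{\otimes p}$ both $g-1$ and the norm vanish.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} P.~Albers, K.~Cieliebak and U.~Frauenfelder. Symplectic Tate homology. \emph{Proc. Lond. Math. Soc.} 112 (2016), 169--205.

\bibitem{BO} F.~Bourgeois and A.~Oancea. $S^1$-equivariant symplectic homology and linearized contact homology. \emph{Int. Math. Res. Not.} (2017), no.~13.

\bibitem{CFO} K.~Cieliebak, U.~Frauenfelder and A.~Oancea. Rabinowitz Floer homology and symplectic homology. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).

\bibitem{CO} K.~Cieliebak and A.~Oancea. Multiplicative structures on cones and duality. arXiv:2008.13165.

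\bibitem{Goodwillie} T.~Goodwillie. Cyclic homology, derivations, and the free loopspace. \emph{Topology} 24 (1985), 187--215.

\bibitem{HSW} M.~Hu, V.~Shende and D.~Wang. A proper dg algebra which does not cogenerate. arXiv:2609.34193.

\bibitem{Hutchings} M.~Hutchings. Floer homology of families~I. \emph{Algebr. Geom. Topol.} 8 (2008).

\bibitem{Kaledin} D.~Kaledin. Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie. \emph{Pure Appl. Math. Q.} 4 (2008).

\bibitem{May} J.~P.~May. A general algebraic approach to Steenrod operations. In \emph{Lecture Notes in Math.} 168, Springer, 1970.

\bibitem{PSS} S.~Piunikhin, D.~Salamon and M.~Schwarz. Symplectic Floer--Donaldson theory and quantum cohomology. In \emph{Contact and symplectic geometry}, Cambridge Univ. Press, 1996.

\bibitem{Rezchikov} S.~Rezchikov. Cyclotomic structures on symplectic cohomology. Preprint, 2024.

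\bibitem{Ritter} A.~Ritter. Topological quantum field theory structure on symplectic cohomology. \emph{J. Topol.} 6 (2013).

\bibitem{Seidel08} P.~Seidel. A biased view of symplectic cohomology. In \emph{Current developments in mathematics 2006}, 211--254.

\bibitem{Seidel15} P.~Seidel. The equivariant pair-of-pants product in fixed point Floer cohomology. \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem{SS} P.~Seidel and J.~Solomon. Symplectic cohomology and $q$-intersection numbers. \emph{Geom. Funct. Anal.} 22 (2012).

\bibitem{SZ} E.~Shelukhin and J.~Zhao. The $\Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology. \emph{J. Symplectic Geom.} 19 (2021).

\bibitem{Shende} V.~Shende. An algebraic approach to the algebraic Weinstein conjecture. arXiv:2101.03469.

\bibitem{Viterbo} C.~Viterbo. Functors and computations in Floer homology with applications,~I. \emph{Geom. Funct. Anal.} 9 (1999), 985--1033.

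\bibitem{Zhao} J.~Zhao. Periodic symplectic cohomologies. \emph{J. Symplectic Geom.} 17 (2019).

\end{thebibliography}

\end{document}
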